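\documentclass[11pt]{amsart}
\usepackage[a4paper, margin=90pt]{geometry}
\usepackage{amssymb,mathtools}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\con}{\mathfrak{m}}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\diff}{Diff}
\DeclareMathOperator{\dist}{dist}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{theoremain}{Theorem}
\renewcommand{\thetheoremain}{\Alph{theoremain}}
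\newtheorem{corollarymain}[theoremain]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Generic stable ergodicity]{Stable ergodicity is open and dense\\ for groups generated near the identity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on every closed connected manifold, a $\cC^1$-open and $\cC^\infty$-dense set of pairs of diffeomorphisms near the identity generates a group which is minimal and is ergodic with respect to the Lebesgue measure. No invariant volume and no hyperbolicity are assumed. More generally, this holds for $k$-tuples with Lipschitz constants less than $k^c$, where $c>0$ depends only on the dimension. Schottky groups show that a bound of this form is necessary. The proof finds, at every point, approximate relations whose orbits visit some place exactly once. A random perturbation turns these relations into local expansions of any prescribed shape.
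\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $M$ be a closed connected smooth manifold of dimension $d\geq1$. A group of diffeomorphisms of $M$ is \emph{minimal} if all its orbits are dense. It is \emph{ergodic} if each invariant measurable set is null or conull for the Lebesgue measure, which need not be preserved. We write $\gen{\ff}$ for the group generated by a tuple $\ff=(f_1,\dots,f_k)$. The tuple is \emph{robustly minimal} if all $\cC^1$-close tuples generate minimal groups. It is \emph{stably ergodic} if all $\cC^1$-close tuples of class $\cC^{1+\alpha}$, $\alpha>0$, generate ergodic groups.

In dimension greater than one, the first stably ergodic actions were found by Fakhari, Nassiri and Rajabzadeh, who extended Sullivan's expansion argument as follows. For an invertible linear map $A$ between $d$-dimensional Euclidean spaces, put $\con(A):=\|A^{-1}\|^{-1}$, and let $\hat D_xg:=|\det D_xg|^{-1/d}D_xg$.

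\begin{theorem}[{\cite[Theorem A]{FNR}}]\label{thm:FNR}
A minimal group $G$ of $\cC^{1+\alpha}$ diffeomorphisms of a closed Riemannian manifold is ergodic, provided that each unit tangent vector $(x,v)$ admits $g\in G$ with $\con(D_xg)>1$ and $\|\hat D_xg|_{v^\perp}\|<1$.
\end{theorem}

They also constructed a stably ergodic pair on each closed manifold, building on the robustly minimal pairs of \cite{HN}, and showed that a generic pair of matrices near the identity of $\mathrm{SL}(d+1,\R)$ acts stably ergodically on the sphere. The last result rests on the fact, going back to Kuranishi \cite{Ku}, that such a pair generates a dense subgroup of the Lie group. These results do not say how common stable ergodicity is among diffeomorphisms. This is the counterpart, for dissipative group actions, of the density question of Pugh and Shub \cite{PS}.

The purpose of this paper is to show that stable ergodicity is open and dense, on every manifold and in the $\cC^\infty$ topology, wherever words multiply sufficiently faster than their derivatives grow. For a word $w=i_1\cdots i_n$ in the letters $1,\dots,k$, let $f_w:=f_{i_n}\circ\dots\circ f_{i_1}$, and define
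\[
\lambda(\ff):=\lim_{n\to\infty}\frac1n\log\max_{|w|=n}\max\{\|Df_w\|,\|Df_w^{-1}\|\}.
\]
This number does not depend on the metric. It is upper semicontinuous in the $\cC^1$ topology, and it is at most $\log\max_i\|Df_i^{\pm1}\|$.

\begin{theoremain}\label{thm:main}
There is $c=c(d)>0$ such that, for every closed connected $d$-manifold $M$ and every $k\geq2$, some $\cC^1$-open set $\cO\subseteq\diff^1(M)^k$ has the following properties.
\begin{itemize}
\item[(a)] If $\ff\in\cO$, then $\gen\ff$ is minimal and preserves no probability measure.
\item[(b)] If $\ff\in\cO$ is of class $\cC^{1+\alpha}$ for some $\alpha>0$, then $\gen\ff$ is ergodic.
\item[(c)] Every $\ff\in\diff^\infty(M)^k$ with $\lambda(\ff)<c\log k$ is a $\cC^\infty$ limit of smooth tuples in $\cO$.
\end{itemize}
\end{theoremain}

Since smooth maps are dense in each $\cC^r$, $r$ an integer, two consequences are immediate. The first is a nonlinear version of the result on matrices quoted above.

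\begin{corollarymain}\label{cor:id}
Fix a Riemannian metric on $M$. The group of isometries, and in particular the identity, has a neighbourhood $\cU\subseteq\diff^1(M)$ with the following property. For all $k\geq2$ and $r=2,3,\dots,\infty$, the robustly minimal and stably ergodic tuples are $\cC^1$-open and $\cC^r$-dense in $(\cU\cap\diff^r(M))^k$.
\end{corollarymain}

One can take $\cU=\{f:\|Df^{\pm1}\|<2^c\}$, so $\cU$ does not depend on $r$ and does not restrict higher derivatives. The second consequence is not confined to any small neighbourhood or isotopy class.

\begin{corollarymain}\label{cor:many}
Let $\Lambda>1$, $k\geq\Lambda^{1/c}$ and $r=2,3,\dots,\infty$. Among all $k$-tuples of $\cC^r$ diffeomorphisms with $\|Df_i^{\pm1}\|<\Lambda$, the robustly minimal and stably ergodic ones are $\cC^1$-open and $\cC^r$-dense.
\end{corollarymain}

Neither hypothesis of Theorem \ref{thm:main} can be dropped. Morse--Smale diffeomorphisms accumulate on the identity, so two generators are needed. Schottky groups show that $c$ cannot exceed $2/d$ (Example \ref{ex:schottky}).

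On the circle, groups generated by diffeomorphisms $\cC^2$-close to rotations are understood through Duminy's theorem and its ergodic complement due to Navas \cite{Na}. In higher dimensions, Loray and Rebelo \cite{LR} obtained open sets of minimal and ergodic holomorphic examples by perturbing particular models. In the volume-preserving category, generators of dense subgroups of $\mathrm{SO}(d+1)$, $d\geq2$, remain ergodic after smooth perturbation, by Dolgopyat and Krikorian \cite{DK} for even $d$ and by DeWitt, Dolgopyat and Zhang \cite{DDZ} in general. Generic pairs of area-preserving surface diffeomorphisms are transitive \cite{KN}. B\'enard and Zhang \cite{BZ} allow dissipative perturbations, starting from a conservative random walk which satisfies hyperbolicity conditions. To our knowledge, Corollary \ref{cor:id} was not known on any manifold of dimension at least two, even for minimality alone.

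\subsection{From approximate relations to expansions}

Theorem \ref{thm:main} is deduced from the next result, which shows that the hypotheses of Theorem \ref{thm:FNR} can be created everywhere at once. Normal coordinates refer to the metric fixed in Section \ref{sec:def}.

\begin{theoremain}\label{thm:linear}
Let $k\geq2$ and $\ff\in\diff^\infty(M)^k$ satisfy $\lambda(\ff)<c\log k$. Every $\cC^\infty$ neighbourhood of $\ff$ contains, for arbitrarily small values of $\tau>0$, a tuple $\bg$ with the following property. For each $x$ in some $\tau$-dense subset of $M$ and each $d\times d$ matrix $A$ with $\|A\|\leq1$, there is $U\in\gen\bg$ which, in normal coordinates at $x$, satisfies
\begin{equation}\label{eq:linear}
|U(0)|\leq\tau^{0.99},\qquad \|D_zU-I-\tau^{2/3}A\|\leq\tau^{0.89}\quad\text{for }|z|\leq\tau^{1/4}.
\end{equation}
\end{theoremain}

Here is the idea of the proof. There are $k^N$ words of length $N$, and their derivatives grow slowly. Hence at any point $x$ two of them, $w$ and $w'$, have exponentially close jets, and $f_{w'}^{-1}f_w$ is exponentially close to the identity near $x$. Suppose that the path of $x$ under $w$ applies some generator at a place which, up to distance $\kappa$, is used at no other moment by that generator in either path. A $\cC^r$-small perturbation at that place changes the $1$-jet of $f_{w'}^{-1}f_w$ freely, by an amount of order $\kappa^r$. If $\kappa=e^{-o(N)}$, this dominates the original error, however large $r$ is.

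The difficulty is to find such places for every $x$, because the orbits of $\ff$ may be almost finite over long ranges of scales. We prove by counting that they exist once the random walk satisfies a weak non-concentration estimate. Conversely, perturbing at these places improves the estimate. Alternating the two arguments, we pass from a qualitative transversality statement to the bound $\kappa\geq e^{-K\sqrt N}$.

Two ingredients have earlier sources. The pigeonhole principle is used to find elements locally close to the identity in the theory of circle actions (cf.\ \cite{DKN}). Random local perturbations, combined with a union bound over a net of initial conditions, appear in \cite{MY} and \cite{KH}. Apart from standard tools, the only result we use without proof is Theorem \ref{thm:FNR}.

\medskip
\noindent{\bf Organization.} Section \ref{sec:def} fixes notation, defines $\cO$, and proves parts (a) and (b) of Theorem \ref{thm:main}. The counting argument is in Section \ref{sec:free}, and the perturbations are described in Section \ref{sec:random}. Section \ref{sec:spread} combines them to obtain non-concentration. In Section \ref{sec:global} we prove Theorem \ref{thm:linear} and complete the proof of Theorem \ref{thm:main}. Section \ref{sec:questions} raises some questions.

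\section{Preliminary definitions and notations}\label{sec:def}

We embed $M$ in $\R^\nu$, $\nu=2d+1$, and give it the induced Riemannian metric. The nearest point projection onto $M$ is denoted by $\pi$. A map $g:M\to M$ is regarded as $\R^\nu$-valued, and $\|g\|_j$ is its $\cC^j$ norm. For tuples, $\|\bg-\ff\|_j:=\max_i\|g_i-f_i\|_j$. We put $\Delta:=d+d^2$, the dimension of the space of $1$-jets at a point of maps $M\to M$.

Words are always positive, that is, they contain no inverses. The \emph{branch} at $x$ of a word $w=i_1\cdots i_n$ is the sequence $x_0=x$, $x_t=f_{i_t}(x_{t-1})$. For $0\leq t<n$, its \emph{step} at time $t$ has \emph{base point} $x_t$ and \emph{letter} $i_{t+1}$. In a random word, the letters are independent and uniformly distributed.

\subsection{The open set}

\begin{definition}\label{def:O}
The set $\cO$ consists of the tuples $\ff\in\diff^1(M)^k$ which satisfy the following conditions, for some $\sigma\in(0,1)$ and some $R>0$ less than half the injectivity radius.
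\begin{itemize}
\item[(O1)] For each $y\in M$ there is $U\in\gen\ff$ such that $\con(DU)>1+\sigma$ on $\overline{B(y,R)}$ and $\dist(U(y),y)<\sigma R/2$.
\item[(O2)] For each unit tangent vector $(y,v)$ there is $U\in\gen\ff$ such that $\con(D_yU)>1$ and $\|\hat D_yU|_{v^\perp}\|<1$.
\end{itemize}
\end{definition}

\begin{proposition}\label{prop:O}
The set $\cO$ is $\cC^1$-open and satisfies (a) and (b) of Theorem \ref{thm:main}.
\end{proposition}

\begin{proof}
The inequalities are strict. By compactness finitely many elements $U$ suffice, and so $\cO$ is open.

Let $U$ be as in (O1). Pulling back paths by $U$ shows that
\begin{equation}\label{eq:balls}
U(B(y,s))\supseteq B(U(y),(1+\sigma)s)\ \text{ for } s\leq R,\qquad U(B(y,R))\supseteq B(y,(1+\tfrac\sigma2)R).
\end{equation}
Let $\Omega$ be a non-empty open invariant set. By the first inclusion it contains a ball of radius $R$. By the second, if it contains $B(y,R)$, then it contains $B(y',R)$ for all $y'$ within $\sigma R/2$ of $y$. As $M$ is connected, $\Omega=M$. Thus $\gen\ff$ is minimal, and (b) follows from Theorem \ref{thm:FNR}.

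By the second inclusion in \eqref{eq:balls}, a finite invariant measure vanishes on every open annulus $\{z:R<\dist(z,y)<(1+\sigma/2)R\}$. These annuli cover $M$, so the measure is zero.
\end{proof}

\subsection{Growth of derivatives}\label{subsec:standing}

The constant $c=c(d)\in(0,1/7)$ will be chosen in Section \ref{sec:global}. Until the end of the proof of Theorem \ref{thm:linear}, we fix $k\geq2$, an integer $r\geq7$, and a smooth tuple $\ff^0$ with
\[
\lambda(\ff^0)<\lambda:=c\log k.
\]
Let $\cV$ be a small $\cC^r$-ball of smooth tuples centred at $\ff^0$, and let $s\cV$ be the concentric ball with $s$ times its radius. As $r$ and the radius vary, these balls form a basis of $\cC^\infty$ neighbourhoods of $\ff^0$.

The letter $C$ stands for constants depending only on $d$. The letter $K$ stands for constants that may also depend on $M,k,r$ and $\cV$, and so may the meaning of ``large''. When words of length $N$ are considered, we write
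\[
H:=e^{7\lambda N}\leq k^N .
\]

\begin{lemma}\label{lem:growth}
If $\cV$ is small and $N$ is large, then for all $\ff,\bg\in\cV$ and $|w|\leq N$, the maps $f_w^{\pm1}$ are $H$-Lipschitz and satisfy $\|f_w^{\pm1}\|_6\leq H$. Moreover,
\begin{align}
\dist(g_w(x'),f_w(x))&\leq H^2\big(\dist(x',x)+\|\bg-\ff\|_0\big),\label{eq:dev0}\\
\|g_w-f_w\|_5&\leq H^C\|\bg-\ff\|_5.\label{eq:dev5}
\end{align}
\end{lemma}

\begin{proof}
For some $n$, the tuple $\ff^0$ satisfies $\|Df_w^{\pm1}\|<e^{\lambda n}$ for all words of length $n$. This persists on a small $\cV$, and gives $\|Df_w^{\pm1}\|\leq Ke^{\lambda|w|}$ for all $w$.

Let $2\leq j\leq6$ and work in charts along a branch. The derivative $D^j(f_i\circ f_u)$ equals $Df_i\cdot D^jf_u$ plus a remainder. Each term of the remainder is a bounded multilinear expression in at least two derivatives of $f_u$, whose orders add up to $j$. Hence $D^jf_w$ is the sum, over the prefixes $u$ of $w$, of these remainders multiplied by the first derivative of the rest of the word. Induction on $j$ gives the bound $K|w|^{j-1}e^{j\lambda|w|}$. Inverses are treated in the same way. This proves the first assertion. Both \eqref{eq:dev0} and \eqref{eq:dev5} follow by replacing $f_i$ with $g_i$ one letter at a time.
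\end{proof}

\section{Free steps}\label{sec:free}

In this section the tuple $\ff$ is fixed and only the words are random. We show that, if branches seldom come back to places already visited, then any large set of words contains pairs which can be perturbed independently.

\subsection{Concentration and repetition}

For $n\geq1$ and $\kappa>0$, define
\begin{align*}
p_\ff(n,\kappa)&:=\max_{x,y\in M}\PP\big(\dist(x_n,y)\leq\kappa\big),\\
q_\ff(n,\kappa)&:=\max_{x\in M}\frac1n\,\EE\,\#\{t<n:\dist(x_t,x_{t'})\leq\kappa\text{ for some }t'<t\},
\end{align*}
where $(x_t)$ is the branch at $x$ of a random word. Both are non-decreasing in $\kappa$. By conditioning on the first letters, $p_\ff(n,\kappa)$ is non-increasing in $n$.

\begin{definition}\label{def:spread}
Let $m$ be a positive integer. The tuple $\ff$ is \emph{$(m,\kappa)$-spread} if
\[
p_\ff(m,\kappa)\leq m^{-5},\qquad p_\ff(m^2,\kappa)\leq m^{-10},\qquad q_\ff(m^2,\kappa)\leq10^{-4}-4/m.
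\]
Whenever this notion is used, we put $n:=m^2$ and $N:=m^4$.
\end{definition}

Fix $x\in M$ and a finite set $S\subseteq M$, and consider the branch at $x$ of a word of length $N$. A time $t<N$ is \emph{bad} if $x_t$ is within $\kappa$ of $S\cup\{x_{t'}:t'<t\}$. It is \emph{isolated} if $x_t$ is at distance greater than $\kappa/2$ from $S$ and from all $x_{t'}$ with $t'<N$, $t'\neq t$. The word is \emph{$S$-typical} if at most $N/500$ times are not isolated.

\begin{lemma}\label{lem:typical}
Let $\ff$ be $(m,\kappa)$-spread. Then $q_\ff(N,\kappa)\leq10^{-4}-4/n$. If $|S|\leq2QN$ and $m$ is large in terms of $Q$, then a random word of length $N$ is $S$-typical with probability at least $1-\exp(-10^{-7}n)$.
\end{lemma}

\begin{proof}
Cut $[0,N)$ into $n$ blocks of length $n$. Fix a block and condition on the branch up to its first time. The expected number of times in the block at which the branch is within $\kappa$ of an earlier point of the same block is at most $nq_\ff(n,\kappa)$.

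The set $S$ and the previous blocks contribute at most $(2Q+1)N$ points. At a given time, other than the first $m$ times of the block, the branch is within $\kappa$ of one of these points with probability at most $(2Q+1)Nm^{-5}=(2Q+1)/m$. So the conditional expectation of the number of bad times in the block is at most
\begin{equation}\label{eq:block}
n\Big(q_\ff(n,\kappa)+\frac{2Q+2}m\Big).
\end{equation}
Taking $S=\emptyset$ and $Q=0$ gives $q_\ff(N,\kappa)\leq10^{-4}-2/m\leq10^{-4}-4/n$.

For large $m$, the bound \eqref{eq:block} is at most $2\cdot10^{-4}n$. Each block has at most $n$ bad times. By the Azuma--Hoeffding inequality, the total number of bad times exceeds $N/1000$ with probability at most $\exp(-10^{-7}n)$.

The points at times that are not bad are more than $\kappa$ apart from each other and from $S$. So a point at a bad time is within $\kappa/2$ of at most one of them. Hence the number of non-isolated times is at most twice the number of bad times.
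\end{proof}

\subsection{Independent pairs}

The next lemma says that a typical word can almost be reconstructed from the approximate positions and the letters of its steps, without knowing their order.

\begin{lemma}[Key Lemma]\label{lem:key}
Let $\cW$ be a set of more than $k^{N/2}$ words of length $N$, all $S$-typical. Then there are $w,w'\in\cW$ and an isolated time $t$ of $w$ with the following property: no step of $w'$ having the same letter as the step of $w$ at time $t$ has its base point within $\kappa/4$ of $x_t$.
\end{lemma}

\begin{proof}
Suppose not, and fix $w'\in\cW$, with branch $(x'_t)$. For any $w\in\cW$, each isolated time $t$ of $w$ can then be matched with a time $t'$ of $w'$ such that the two steps have the same letter and $\dist(x_t,x'_{t'})\leq\kappa/4$. The points at isolated times of $w$ are more than $\kappa/2$ apart, so the matching is injective. Let $T$ be the set of times of $w$ that are not isolated, or are matched with a non-isolated time of $w'$. Then $|T|\leq N/250$.

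We claim that $T$ and the letters of the steps at times in $T$ determine $w$. Suppose that the first $t$ letters are known, so that $x_t$ is known, and let $t\notin T$. Exactly one isolated time $t'$ of $w'$ satisfies $\dist(x_t,x'_{t'})\leq\kappa/4$, and the next letter of $w$ is the letter of that step of $w'$. This proves the claim. Since $250e<2^{10}\leq k^{10}$, we get
\[
|\cW|\leq\sum_{j\leq N/250}\binom Njk^j\leq(250ek)^{N/250}\leq k^{11N/250},
\]
a contradiction.
\end{proof}

\begin{definition}\label{def:independent}
Pairs of words $(w_a,w_a')$, $1\leq a\leq Q$, are \emph{$\kappa$-independent at $x$} if, for each $a$, the branch of $w_a$ at $x$ has a step, called \emph{free}, with the following property. Its base point is at distance greater than $\kappa/4$ from the base point of every other step with the same letter in the $2a$ branches at $x$ of $w_1,w_1',\dots,w_a,w_a'$. Here steps are counted with multiplicity.
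\end{definition}

\begin{proposition}\label{prop:pairs}
Let $Q\geq1$, and let $\ff$ be $(m,\kappa)$-spread, with $m$ large in terms of $Q$. Let $\cW$ be a set of at least $N^{-5}k^N$ words of length $N$, divided into at most $k^{N/4}$ classes. Then for every $x\in M$ there are $Q$ pairs of words of $\cW$ which are $\kappa$-independent at $x$, and such that the two words of each pair lie in the same class.
\end{proposition}

\begin{proof}
We choose the pairs successively. Let $S$ be the set of base points of the steps of the words already chosen, so $|S|\leq2QN$. By Lemma \ref{lem:typical}, at least $\frac12N^{-5}k^N$ words of $\cW$ are $S$-typical. More than $k^{N/2}$ of them lie in a single class, and Lemma \ref{lem:key} provides the next pair.
\end{proof}

\section{Random perturbations}\label{sec:random}

Now the words are fixed and the tuple is random. Let $\ff\in\frac12\cV$, let $\kappa,\tau>0$, with $\kappa$ small in terms of $M$, and put $\rho:=\kappa/100$. Choose a maximal $\rho$-separated set $\{y_b\}\subseteq M$. Fix a smooth function $\chi$ on $\R^\nu$, equal to $1$ on the ball of radius $2$ and supported in the ball of radius $3$, and let $\chi_b(y):=\chi((y-y_b)/\rho)$. For each letter $i$ and each $b$, take a random affine map
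\[
L_{i,b}(y):=\xi_{i,b}+\Xi_{i,b}(y-y_b),\qquad \xi_{i,b}\in\R^\nu,\quad\Xi_{i,b}\in\R^{\nu\times\nu}.
\]
All the entries are independent and uniformly distributed in $[-\tau,\tau]$. The \emph{random $(\kappa,\tau)$-perturbation} of $\ff$ is the smooth tuple $\bg$ given by
\[
g_i:=\pi\circ\Big(f_i+\sum_b\chi_bL_{i,b}\Big).
\]
The supports of the $\chi_b$ have bounded overlap. Hence, for all values of the parameters,
\begin{equation}\label{eq:size}
\|\bg-\ff\|_0\leq K\tau,\qquad\|\bg-\ff\|_r\leq K\tau\kappa^{-r},
\end{equation}
as long as $\tau\kappa^{-r}$ is small. We always take it so small that $\bg\in\cV$. We also assume that $N$ is large and that
\begin{equation}\label{eq:admissible}
\tau^{1/2}H^3\leq\kappa.
\end{equation}
By \eqref{eq:dev0}, it follows that
\begin{equation}\label{eq:shadow}
\dist(g_w(x'),f_w(x))\leq\rho/2\qquad\text{if }|w|\leq N\text{ and }\dist(x',x)\leq\tau^{1/2}.
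\end{equation}

Suppose that the pairs $(w_a,w'_a)$ of words of length $N$ are $\kappa$-independent at $x$ for $\ff$. Fix $a$ and write $w_a=u\,i\,v$, where the displayed letter $i$ is that of the free step. Choose $b$ such that $y_b$ is within $\rho$ of the base point $f_u(x)$. We call $L_{i,b}$ the \emph{parameter of the $a$-th pair}. Let $\bh$ be the tuple obtained from $\bg$ by setting this parameter equal to zero.

\begin{lemma}\label{lem:random}
In this situation, the following hold.
\begin{itemize}
\item[(a)] Near each point within $\tau^{1/2}$ of $x$, we have $g_{w_a}=h_v\circ g_i\circ h_u$, and $g_w=h_w$ for $w=w_a'$ and for all words $w$ of the first $a-1$ pairs.
\item[(b)] Condition on all parameters other than $L_{i,b}$, and let $z:=h_u(x)$. The point $g_i(z)$ lies in a given ball of radius $\delta$ with probability at most $K(\delta/\tau)^d$. The jet $(g_i(z),D_zg_i)$ lies in a given ball of radius $\delta$ with probability at most $K(\delta/\tau)^\Delta$.
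\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{eq:shadow}, the perturbed base point of the free step is within $3\rho/2$ of $y_b$. The perturbed base points of all other steps with letter $i$ in the first $a$ pairs are more than $23\rho$ away from $y_b$, so they lie outside the support of $\chi_b$. This gives (a).

For (b), note that $\chi_b=1$ near $z$. So the $1$-jet at $z$ of the map $f_i+\sum_{b'}\chi_{b'}L_{i,b'}$ equals
\[
(P,P'):=(P_0,P_0')+\big(\xi_{i,b}+\Xi_{i,b}(z-y_b),\ \Xi_{i,b}|_{T_zM}\big)\in\R^\nu\times\mathrm{Hom}(T_zM,\R^\nu),
\]
where $(P_0,P'_0)$ is fixed by the conditioning. This is a uniformly surjective affine function of $(\xi_{i,b},\Xi_{i,b})$. The jet of $g_i$ is $(\pi(P),D_P\pi\circ P')$. This map of $(P,P')$ is a submersion onto the $\Delta$-dimensional manifold of $1$-jets at $z$. On the bounded region concerned, its derivative is uniformly surjective and its $\cC^2$ norm is bounded. The image of the uniform distribution on a small cube of side $2\tau$ therefore has density at most $K\tau^{-\Delta}$. In the same way, $\pi(P)$ has density at most $K\tau^{-d}$ on $M$.
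\end{proof}

We shall use the lemma through the following observation. Let $E_1,\dots,E_Q$ be events. Suppose that, for each $a$, the events $E_1,\dots,E_{a-1}$ do not depend on the parameter of the $a$-th pair, and that $E_a$ has conditional probability at most $\beta$ given all the other parameters. Integrating in decreasing order of $a$ yields
\begin{equation}\label{eq:product}
\PP(E_1\cap\dots\cap E_Q)\leq\beta^Q.
\end{equation}

\section{Non-concentration at subexponential scales}\label{sec:spread}

The goal of this section is the following statement.

\begin{theorem}\label{thm:spread}
There is $K>0$ such that, for arbitrarily large $m$, the ball $\frac12\cV$ contains an $(m,\kappa)$-spread tuple with $\kappa=e^{-Km^2}$.
\end{theorem}

\subsection{The initial scale}

We start with a version that gives no control of $\kappa$.

\begin{lemma}\label{lem:initial}
Each tuple in a residual subset of $\diff^\infty(M)^k$ has the following property: for every large $m$, it is $(m,\kappa)$-spread for some $\kappa>0$.
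\end{lemma}

\begin{proof}
Consider a finite directed graph with $V$ vertices and $E>V$ edges. Its edges are labelled by letters, and no two of them have the same label and the same source. A \emph{realization} is an injective map $s\mapsto y_s$ from the vertices to $M$ such that $f_i(y_s)=y_{s'}$ for each edge $s\to s'$ labelled $i$. These are $Ed$ equations in $Vd$ unknowns. Since the sources of equally labelled edges are distinct points, the $E$ values $f_i(y_s)$ can be moved independently by perturbing $\ff$. By the parametric transversality theorem, a residual set of tuples admits no realization of any of these countably many graphs.

Fix such a tuple. For $x\in M$, form the connected graph whose vertex set is the $\gen\ff$-orbit of $x$, with an edge $y\to f_i(y)$ for each $y$ and $i$. It has at most one cycle, and a branch is a non-backtracking path in it. In such a graph, at most two non-backtracking paths of given length join two given vertices. So at most two words of a given length send $x$ to the same point.

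A branch can repeat a vertex only if the cycle is directed and the vertex lies on it. Once the branch leaves the cycle, it never returns. At each vertex of a directed cycle, exactly one letter keeps the branch on the cycle. So the expected number of times at which a random branch repeats a vertex is at most $\sum_{j\geq0}k^{-j}\leq2$.

Now fix $m$. By compactness of $M$, there is $\kappa>0$ with the following property: for each $x$ there is $x^*$ such that $\dist(f_u(x),f_{u'}(x))\leq2\kappa$ implies $f_u(x^*)=f_{u'}(x^*)$, for all words $u,u'$ of length at most $m^2$. Hence
\[
p_\ff(m,\kappa)\leq2k^{-m},\qquad p_\ff(m^2,\kappa)\leq2k^{-m^2},\qquad q_\ff(m^2,\kappa)\leq2/m^2.
\]
These bounds suffice when $m$ is large.
\end{proof}

\subsection{Improving the scale}

\begin{lemma}\label{lem:step}
Let $\ff\in\frac12\cV$ be $(m,\kappa)$-spread, with $m$ large and $\kappa$ small in terms of $M$. Then there is a smooth tuple $\bg$ with $\|\bg-\ff\|_r\leq k^{-N}$ which is $(m^2,\kappa')$-spread, where
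\[
\kappa':=(\kappa k^{-N})^{4(r+1)}.
\]
\end{lemma}

\begin{proof}
Put $\tau:=(\kappa k^{-N})^{r+1}$, so that $\kappa'=\tau^4$ and $\tau\leq k^{-8N}$. Condition \eqref{eq:admissible} holds. Let $\bg$ be the random $(\kappa,\tau)$-perturbation of $\ff$. By \eqref{eq:size}, $\|\bg-\ff\|_r\leq k^{-N}$. By \eqref{eq:shadow} and Lemma \ref{lem:typical}, for all values of the parameters,
\[
p_\bg(n,\kappa')\leq p_\ff(n,\kappa)\leq n^{-5},\qquad q_\bg(N,\kappa')\leq q_\ff(N,\kappa)\leq10^{-4}-4/n.
\]
It remains to find parameters for which $p_\bg(N,\kappa')\leq N^{-5}$.

Let $\cN\subseteq M$ be a $\kappa'$-dense set with at most $K(\kappa')^{-d}$ points. Consider $x\in\cN$ and two pairs of words of length $N$ which are $\kappa$-independent at $x$ for $\ff$. For $a=1,2$, let $E_a$ be the event
\[
\dist(g_{w_a}(x),g_{w_a'}(x))\leq4H\kappa'.
\]
By Lemma \ref{lem:random}(a), the event $E_1$ does not depend on the parameter of the second pair. Given all parameters except that of the $a$-th pair, $E_a$ forces $g_i(z)$ to lie within $4H^2\kappa'$ of the known point $h_v^{-1}(h_{w_a'}(x))$. So Lemma \ref{lem:random}(b) and \eqref{eq:product} give
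\[
\PP(E_1\cap E_2)\leq K(H^2\kappa'/\tau)^{2d}.
\]
The sum of these probabilities, over all $x\in\cN$ and all choices of the four words, is at most
\[
K(\kappa')^{-d}\,k^{4N}\,(H^2\kappa'/\tau)^{2d}\leq K\big(\kappa'k^{8N}\tau^{-2}\big)^d\leq K\tau^d<1.
\]
Choose parameters for which none of the events $E_1\cap E_2$ occurs.

Suppose that $p_\bg(N,\kappa')>N^{-5}$. Then there are $x',y\in M$ and a set $\cW$ of more than $N^{-5}k^N$ words with $\dist(g_w(x'),y)\leq\kappa'$. Take $x\in\cN$ within $\kappa'$ of $x'$. The points $g_w(x)$, $w\in\cW$, are within $4H\kappa'$ of each other. Proposition \ref{prop:pairs}, applied to $\ff$ with a single class, gives two pairs in $\cW$ which are $\kappa$-independent at $x$. For these pairs $E_1\cap E_2$ occurs, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:spread}]
Take a tuple in $\frac14\cV$ given by Lemma \ref{lem:initial}, then a large $m_0$, and then a small $\kappa_0$ such that the tuple is $(m_0,\kappa_0)$-spread. Applying Lemma \ref{lem:step} repeatedly, we obtain $(m_j,\kappa_j)$-spread tuples with $m_{j+1}=m_j^2$. They stay in $\frac12\cV$, since $\sum_jk^{-m_j^4}$ is small when $m_0$ is large. The numbers $\beta_j:=m_j^{-2}\log(1/\kappa_j)$ satisfy
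\[
\beta_{j+1}=4(r+1)\big(m_j^{-2}\beta_j+\log k\big),
\]
so they are bounded by some $K$. A spread tuple remains spread when $\kappa$ is decreased, and the theorem follows.
\end{proof}

\section{Density of stably ergodic actions}\label{sec:global}

\subsection{Proof of Theorem \ref{thm:linear}}

We keep the conventions of \S\ref{subsec:standing}, with $\ff^0$ the tuple to be approximated. Let $\ff\in\frac12\cV$ be $(m,\kappa)$-spread as in Theorem \ref{thm:spread}, with $m$ large. Thus $\kappa=e^{-K\sqrt N}$. Put
\[
\ell:=\nu\binom{d+5}5,\qquad Q:=4\Delta+400d,\qquad\tau:=k^{-N/(10\ell)},\qquad\theta:=\tau^{1/100}.
\]
For large $N$, any constant $K$ is less than $H$, and so is $\kappa^{-r}$. Also, $H=\tau^{-70\ell c}$. Only finitely many powers $H^C$ occur below, and their exponents depend only on $d$. We choose $c=c(d)$ so small that each of them satisfies
\begin{equation}\label{eq:c}
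H^C\leq\tau^{-1/1000}.
\end{equation}
Let $\bg$ be the random $(\kappa,\tau)$-perturbation of $\ff$. Since $\tau$ is exponentially small in $N$ while $\kappa$ is not, $\bg\in\cV$ and \eqref{eq:admissible} holds. This is the reason why $c$ does not depend on $r$.

Fix a $\tau$-dense set $\cN\subseteq M$ with at most $K\tau^{-d}$ points.

\medskip
\noindent\textbf{Step 1.} \emph{Approximate relations.}

Let $x\in\cN$. The $5$-jet at the origin of $f_w\circ\exp_x:\R^d\to\R^\nu$ has $\ell$ coordinates. For $|w|=N$, each of them is bounded by $KH$. Divide the words of length $N$ into classes according to the cube, in a grid of side $\tau$, which contains this jet. There are at most $\tau^{-2\ell}=k^{N/5}$ classes. By Proposition \ref{prop:pairs}, we can fix $Q$ pairs $(w_a,w_a')$ which are $\kappa$-independent at $x$ for $\ff$, each contained in one class. Define
\[
W_a:=g_{w_a'}^{-1}\circ g_{w_a}\in\gen\bg,
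\]
and read these maps in normal coordinates at $x$.

By \eqref{eq:dev5} and \eqref{eq:size}, the $5$-jets at $x$ of $g_{w_a}$ and $g_{w_a'}$ differ by at most $H^C\tau$. Compose with the inverse of either map and use Lemma \ref{lem:growth}. It follows that the $5$-jets of $W_a^{\pm1}$ at the origin are within $H^C\tau$ of that of the identity, and that the $\cC^6$ norms of $W_a^{\pm1}$ are at most $H^C$. Since $(\tau^{1/4})^4=\tau$, Taylor's formula gives
\begin{equation}\label{eq:near}
\|W_a^{\pm1}-\id\|_{\cC^2(\{|z|\leq2\tau^{1/4}\})}\leq\varepsilon:=H^C\tau.
\end{equation}
This holds for all values of the parameters.

\medskip
\noindent\textbf{Step 2.} \emph{The perturbed relations span all $1$-jets.}

Let $J_a:=(W_a(0),D_0W_a-I)\in\R^\Delta$. We claim that the parameters can be chosen so that
\begin{equation}\label{eq:span}
\max_{1\leq a\leq Q}|\langle\zeta,J_a\rangle|\geq\theta\tau\qquad\text{for all }x\in\cN\text{ and all unit vectors }\zeta\in\R^\Delta.
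\end{equation}

Fix $x$ and $a$. By \eqref{eq:near}, all the points $W_1(x),\dots,W_a(x)$ are within $\tau^{1/2}$ of $x$, so Lemma \ref{lem:random}(a) applies at them as well as at $x$. It shows that $J_1,\dots,J_{a-1}$ do not depend on the parameter of the $a$-th pair, and that near $x$
\[
W_a=h_{w_a'}^{-1}\circ h_v\circ g_i\circ h_u.
\]
Condition on the other parameters. By Lemma \ref{lem:growth}, if $J_a$ lies in a given ball of radius $\theta\tau$, then the $1$-jet of $g_i$ at $h_u(x)$ lies in a given ball of radius $H^C\theta\tau$. By Lemma \ref{lem:random}(b), this has probability at most $H^C\theta^\Delta$.

For a unit vector $\zeta$, the part of the slab $\{|\langle\zeta,\cdot\rangle|\leq2\theta\tau\}$ allowed by \eqref{eq:near} is covered by $H^C\theta^{1-\Delta}$ balls of radius $\theta\tau$. Hence $|\langle\zeta,J_a\rangle|\leq2\theta\tau$ has conditional probability at most $H^C\theta\leq\theta^{1/2}$. By \eqref{eq:product}, this happens for all $a$ with probability at most $\theta^{Q/2}$.

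Now let $x$ range over $\cN$, and let $\zeta$ range over a $\theta^{3/2}$-dense subset of the unit sphere with at most $\theta^{-2\Delta}$ points. The total probability is at most
\[
K\tau^{-d}\,\theta^{-2\Delta}\,\theta^{Q/2}=K\tau^d<1.
\]
Choose parameters outside these events. Since $\theta^{3/2}|J_a|\leq\theta\tau$, we obtain \eqref{eq:span} for every unit vector. From now on $\bg$ is fixed.

\medskip
\noindent\textbf{Step 3.} \emph{Linear combinations of relations.}

Let $x\in\cN$ and $\|A\|\leq1$. By \eqref{eq:span}, the convex hull of the vectors $\pm J_a$ contains the ball of radius $\theta\tau$ about the origin. So there are real numbers $s_a$ with
\[
(0,\tau^{2/3}A)=\sum_as_aJ_a,\qquad\sum_a|s_a|\leq\frac{\sqrt d\,\tau^{2/3}}{\theta\tau}.
\]
Round each $s_a$ towards zero to an integer $j_a$, and let $U:=W_1^{j_1}\circ\dots\circ W_Q^{j_Q}$. This is a product of $j:=\sum_a|j_a|$ factors $V_1,\dots,V_j$, each equal to some $W_a^{\pm1}$. By \eqref{eq:c},
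\[
\varepsilon\leq\tau^{0.999},\qquad j\varepsilon\leq\tau^{0.65}.
\]
The $1$-jet of $W_a^{-1}-\id$ at the origin is $-J_a+O(\varepsilon^2)$. Taking the rounding into account, we get
\[
\sum_{l=1}^j\big(V_l(0),\,D_0V_l-I\big)=(0,\tau^{2/3}A)+O(\varepsilon).
\]
By \eqref{eq:near}, a point with $|z|\leq\tau^{1/4}$ moves by at most $j\varepsilon$ under the partial products. It therefore stays in the ball on which \eqref{eq:near} holds. Consequently,
\begin{align*}
U(0)&=\sum_lV_l(0)+O(j^2\varepsilon^2)=O(\tau^{0.999}),\\
D_zU&=I+\sum_l(D_0V_l-I)+O(j\varepsilon\tau^{1/4}+j^2\varepsilon^2)=I+\tau^{2/3}A+O(\tau^{0.9}).
\end{align*}
The implied constants depend only on $d$. This gives \eqref{eq:linear} for large $N$. Since $\tau\to0$ as $m\to\infty$, Theorem \ref{thm:linear} is proved. \qed

\subsection{Proof of Theorem \ref{thm:main}}

By Proposition \ref{prop:O}, it remains to show that the tuple $\bg$ of Theorem \ref{thm:linear} belongs to $\cO$ when $\tau$ is small. Put $s:=\tau^{2/3}$.

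Let $U$ satisfy \eqref{eq:linear}, and let $\Gamma(z)$ be the matrix of the metric in normal coordinates. We have $\Gamma(z)=I+O(|z|^2)$, and $|U(z)-z|=o(s)$ for $|z|\leq\tau^{1/4}$. So in the orthonormal frames given by $\Gamma^{-1/2}$, the derivative of $U$ on this ball is
\begin{equation}\label{eq:frame}
\Gamma(U(z))^{1/2}\,D_zU\,\Gamma(z)^{-1/2}=I+sA+o(s),
\end{equation}
uniformly as $\tau\to0$.

Let $y\in M$, and take $x$ as in Theorem \ref{thm:linear} within distance $\tau$ of $y$. First choose $A=I$. By \eqref{eq:frame}, $\con(DU)>1+s/2$ on the closed ball of radius $\tau^{1/4}/2$ about $y$. Moreover,
\[
\dist(U(y),y)\leq2\tau^{0.99}<\tau^{11/12}/8.
\]
This is (O1), with $\sigma=s/2$ and $R=\tau^{1/4}/2$.

Next let $v\in T_yM$ be a unit vector, written in the frame above, and choose $A=\frac12(I+vv^{T})$. By \eqref{eq:frame},
\[
\con(D_yU)\geq1+\frac s2+o(s),\qquad\|D_yU|_{v^\perp}\|\leq1+\frac s2+o(s),
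\]
whereas
\[
|\det D_yU|^{1/d}=1+\frac s2+\frac s{2d}+o(s).
\]
This gives (O2), and completes the proof. \qed

\section{Some questions}\label{sec:questions}

\subsection{The threshold}

The value of $c$ given by the proof is small. The following classical construction shows that the bound in Theorem \ref{thm:main}(c) is nevertheless optimal up to this constant.

\begin{example}\label{ex:schottky}
On the round sphere of dimension $d$, take $2k$ disjoint closed discs $D_i^\pm$ of radius comparable to $k^{-1/d}$. There are M\"obius maps $f_i$ which send the complement of the interior of $D_i^-$ into the interior of $D_i^+$ and satisfy $\|Df_i^{\pm1}\|\leq Ck^{2/d}$. So $\lambda(\ff)\leq\frac2d\log k+C$. The inclusions persist under perturbation. They imply that two disjoint balls lying outside the discs have disjoint orbits. Hence no tuple near $\ff$ generates a minimal or an ergodic group.
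\end{example}

\begin{question}
For given $M$ and $k$, what is the largest $\lambda_*$ such that robustly minimal and stably ergodic tuples are $\cC^\infty$-dense in $\{\ff:\lambda(\ff)<\lambda_*\}$? What is the limit of $\lambda_*/\log k$, if it exists?
\end{question}

\subsection{Dense subgroups}

The elements given by Theorem \ref{thm:linear} are controlled only on small balls. A complete analogue of Kuranishi's theorem would need control on the whole manifold.

\begin{question}
Is there a neighbourhood of the identity in $\diff^\infty(M)$ in which a generic pair generates a dense subgroup of the identity component?
\end{question}

\begin{thebibliography}{99}

\bibitem{BZ} T. B\'enard and Z. Zhang, \emph{Rigidity and equidistribution of random walks by diffeomorphisms near the conservative regime}, arXiv:2605.27008.

\bibitem{DKN} B. Deroin, V. Kleptsyn and A. Navas, \emph{On the ergodic theory of free group actions by real-analytic circle diffeomorphisms}, Invent. Math. \textbf{212} (2018), 731--779.

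\bibitem{DDZ} J. DeWitt, D. Dolgopyat and Z. Zhang, \emph{Ergodicity of (co)expanding on average random dynamical systems}, arXiv:2605.21199.

\bibitem{DK} D. Dolgopyat and R. Krikorian, \emph{On simultaneous linearization of diffeomorphisms of the sphere}, Duke Math. J. \textbf{136} (2007), 475--505.

\bibitem{FNR} A. Fakhari, M. Nassiri and H. Rajabzadeh, \emph{Stable local dynamics: expansion, quasi-conformality and ergodicity}, arXiv:2102.09259.

\bibitem{HN} A. J. Homburg and M. Nassiri, \emph{Robust minimality of iterated function systems with two generators}, Ergodic Theory Dynam. Systems \textbf{34} (2014), 1914--1929.

\bibitem{KH} V. Kaloshin and B. Hunt, \emph{Stretched exponential estimates on growth of the number of periodic points for prevalent diffeomorphisms I}, Ann. of Math. \textbf{165} (2007), 89--170.

\bibitem{KN} A. Koropecki and M. Nassiri, \emph{Transitivity of generic semigroups of area-preserving surface diffeomorphisms}, Math. Z. \textbf{266} (2010), 707--718.

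\bibitem{Ku} M. Kuranishi, \emph{On everywhere dense imbedding of free groups in Lie groups}, Nagoya Math. J. \textbf{2} (1951), 63--71.

\bibitem{LR} F. Loray and J. Rebelo, \emph{Minimal, rigid foliations by curves on $\mathbb{CP}^n$}, J. Eur. Math. Soc. \textbf{5} (2003), 147--201.

\bibitem{MY} C. G. Moreira and J.-C. Yoccoz, \emph{Stable intersections of regular Cantor sets with large Hausdorff dimensions}, Ann. of Math. \textbf{154} (2001), 45--96.

\bibitem{Na} A. Navas, \emph{Sur les groupes de diff\'eomorphismes du cercle engendr\'es par des \'el\'ements proches des rotations}, Enseign. Math. \textbf{50} (2004), 29--68.

\bibitem{PS} C. Pugh and M. Shub, \emph{Stable ergodicity}, with an appendix by A. Starkov, Bull. Amer. Math. Soc. \textbf{41} (2004), 1--41.

\end{thebibliography}

\end{document}
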